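\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{mathptmx,amsmath,amssymb}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{definition}{section}
\numberwithin{corollary}{section}
\numberwithin{remark}{section}
\newtheorem{Ass}{Assumptions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Level spacings of bisingular operators and the Berry--Tabor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study tensor products of one-dimensional operators whose Weyl formula contains a
logarithm, at the scale of the mean spacing of their eigenvalues. For almost every $c>0$
we prove that the spectrum of $(-\Delta+c)\otimes(-\Delta+c)$ on the torus, once the
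symmetries are removed, converges locally to a Poisson process. In particular, the gaps
between consecutive eigenvalues are exponentially distributed. This is the prediction of
the Berry--Tabor conjecture, here for a family of differential operators with a single
real parameter. The same result holds for tensor products of Sturm--Liouville operators
and for Grushin operators with a magnetic flux. It also gives a Poisson law in short
intervals for a deformation of the Dirichlet divisor sum.
\keywords{Berry--Tabor conjecture \and Bisingular operators \and Level spacings \and
Dirichlet divisor problem}
\subclass{35P20 \and 81Q50 \and 11P21 \and 60G55}
\end{abstract}

\section*{Introduction}

Bisingular operators go back to L.~Rodino \cite{Ro}. They form a calculus on the product
of two closed manifolds which contains the tensor products of pseudodifferential
operators on the factors. U.~Battisti \cite{Ba} obtained Weyl's formula for them, and
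showed that the leading term carries a logarithm when the ratio of dimension to order is
the same for the two factors. Further results on tensor products are in \cite{BBC,GPRV}.
The main example of \cite{Ba} is
\[
A_c=(-\Delta+c)\otimes(-\Delta+c)\quad\text{on }\Sp^1\times\Sp^1 ,
\]
whose spectrum is described by the function
\[
D_c(\lambda)=\#\{(m,n)\in\N^2 : (m^2+c)(n^2+c)\le\lambda^2\}\sim\lambda\log\lambda .
\]
Here $\N=\{1,2,\dots\}$. For $c=0$ this is the sum in the Dirichlet divisor problem; see
\cite{Wa} and \cite{La} for recent upper and lower bounds on its remainder.

Weyl's formula gives the mean density of the eigenvalues. Our purpose is to determine how
they fluctuate at the scale of their mean spacing. M.~V.~Berry and M.~Tabor \cite{BT}
conjectured that, for a typical integrable system, they behave at this scale like the
points of a Poisson process, so that the gaps follow an exponential law; see the survey
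\cite{Mk1}. The rigorous results are mainly of two kinds. For families with finitely many
parameters they concern correlation functions of bounded order. The pair correlation was
found by P.~Sarnak \cite{Sa} for almost every flat two-dimensional torus, and by A.~Eskin,
G.~Margulis and S.~Mozes \cite{EMM} and J.~Marklof \cite{Mk2} under Diophantine
conditions, in the latter case for tori with a magnetic flux. J.~M.~VanderKam \cite{VK}
treated correlations up to an order which depends on the dimension of the torus. Such
information does not determine the distribution of the gaps. On the other hand,
Ya.~G.~Sinai \cite{Si} and P.~Major \cite{Mj} proved the full Poisson law for lattice
points near a random curve, drawn from an infinite-dimensional ensemble of curves of low
regularity. To our knowledge, the exponential law had not been proved for any family of
differential operators with finitely many parameters.

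We prove it for $A_c$. The symmetries of $A_c$ are removed by keeping the numbers
$E_{m,n}(c)=\sqrt{(m^2+c)(n^2+c)}$ with $1\le m<n$. Arrange them as $E_1\le E_2\le\dots$
and put $x_k=\frac12E_k\log E_k$, so that $x_k\sim k$. Then, for almost every $c>0$ and
every $s>0$,
\[
\lim_{N\to\infty}\frac1N\,\#\{k\le N : x_{k+1}-x_k>s\}=e^{-s},
\]
and the numbers of eigenvalues in disjoint windows are asymptotically independent Poisson
variables.

The reason can be seen from a short computation. If $m$ is much smaller than $n$ and
$E_{m,n}$ is close to $\lambda$, then
\[
E_{m,n}(c)=n\sqrt{m^2+c}+O\Big(\frac mn\Big),\qquad
\frac{d}{dc}\,n\sqrt{m^2+c}\approx\frac{\lambda}{2m^2}.
\]
The spectrum near $\lambda$ is thus essentially a union of arithmetic progressions, one
for each $m\le\sqrt\lambda$. Each dyadic range $M\le m<2M$ contributes the same density,
and this is the origin of the logarithm in Weyl's formula. When $c$ varies, the
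eigenvalues of such a range move with velocity of order $\lambda/M^2$. Hence there are
intervals of values of $c$ on which a given range moves across many windows, while all
the ranges with much larger $M$ stay almost still. A two-point estimate is then enough to
show that the moving range is uncorrelated with an \emph{arbitrary} bounded function of
the slower ones. In this way we never have to estimate a correlation of order three or
more.

Separation of scales is a known source of Poisson laws. It underlies the theorem of
Z.~Rudnick and A.~Zaharescu \cite{RZ} on lacunary sequences modulo one, and the work of
D.~Dolgopyat and B.~Fayad \cite{DF} on small denominators. For sequences modulo one see
also C.~Lutsko and N.~Technau \cite{LT}. Our final step, in which the ranges are removed
one at a time, is a variant of the classical arguments for superpositions of sparse
processes \cite{Gr} and for locally dependent rare events \cite{AGG}. The logarithm is
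essential to our proof, which therefore does not apply to the Laplacian on a flat torus.
We do not exhibit an individual admissible value of $c$, and we obtain no new bound for
the remainder in the divisor problem.

Section \ref{sec:stat} contains the definition of Poisson statistics and reduces it to
the convergence of a generating functional. In Section \ref{sec:prog} we prove a Poisson
limit theorem for systems of moving progressions. The main result, Theorem \ref{main}, is
stated and proved in Section \ref{sec:main}. In Section \ref{sec:ex} we apply it to
$A_c$, to the function $D_c$ and to some other operators.

\section{Local statistics of a spectrum}
\label{sec:stat}

We write $e(x)=e^{2\pi ix}$ and $\hat f(\theta)=\int f(y)e(-\theta y)\,dy$. The distance
from $x$ to $\Z$ is $\|x\|$, and $|U|$ is the Lebesgue measure of a set $U$. We consider
nondecreasing sequences $(E_k)_{k\ge1}$ of positive numbers such that
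\begin{equation}\label{weyl}
\#\{k:E_k\le\lambda\}\sim\kappa\,\lambda\log\lambda,\qquad\lambda\to\infty,
\end{equation}
for some $\kappa>0$. For large $X$ we put $L=\kappa\log X$. The mean spacing of the
sequence in $[0,X]$ is asymptotic to $1/L$.

\begin{definition}\label{def:poisson}
The sequence $(E_k)$ has \emph{Poisson statistics} if, for all disjoint bounded intervals
$U_1,\dots,U_r$ and all integers $n_1,\dots,n_r\ge0$,
\[
\lim_{X\to\infty}\frac1X\Big|\big\{\lambda\in[0,X]:\#\{k:L(E_k-\lambda)\in U_i\}=n_i,
\ 1\le i\le r\big\}\Big|=\prod_{i=1}^r e^{-|U_i|}\frac{|U_i|^{n_i}}{n_i!}.
\]
\end{definition}

\begin{lemma}\label{lem:gaps}
Suppose that $(E_k)$ has Poisson statistics, and let $x_k=\kappa E_k\log E_k$. Then
\begin{equation}\label{gaps}
\lim_{N\to\infty}\frac1N\,\#\{k\le N:x_{k+1}-x_k>s\}=e^{-s},\qquad s>0.
\end{equation}
\end{lemma}

\begin{proof}
Take $X=E_N$, so that $N\sim LX$ by \eqref{weyl}, and put $\gamma_k=L(E_{k+1}-E_k)$. The
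set of $\lambda\in[E_1,E_N]$ for which $(\lambda,\lambda+s/L]$ contains no term of the
sequence has measure $L^{-1}\sum_{k<N}(\gamma_k-s)_+$. Therefore
\[
\frac1N\sum_{k<N}(\gamma_k-s)_+\longrightarrow e^{-s},\qquad s>0 .
\]
These functions of $s$ are convex and their limit is differentiable, so their right
derivatives converge too. This gives \eqref{gaps} with $\gamma_k$ in place of
$x_{k+1}-x_k$. Finally, $x_{k+1}-x_k=(1+o(1))\gamma_k$ uniformly for
$N/\log N\le k<N$, since $\log E_k\sim\log X$ in this range. \qed
\end{proof}

Let $f\in C_c^\infty(\R)$ with $0\le f\le1$, and let $\chi\in C_c^\infty((0,\infty))$ be a
probability density. We set
\[
w(y)=f(Ly),\qquad \E F=\frac1X\int F(\lambda)\,\chi(\lambda/X)\,d\lambda,\qquad
G_X(f,\chi)=\E\prod_k\big(1-w(E_k-\lambda)\big).
\]
We shall often use the inequality
\begin{equation}\label{prod}
\Big|\prod_k(1-u_k)-\prod_k(1-u'_k)\Big|\le\sum_k|u_k-u'_k|,\qquad u_k,u'_k\in[0,1],
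\end{equation}
and the following bounds, valid for all real $E,E'$ with $C$ depending only on
$f,\chi,\kappa$:
\begin{equation}\label{first}
\E\,w(E-\lambda)\le\frac{C}{X\log X},\qquad
\E\,|w(E-\lambda)-w(E'-\lambda)|\le\frac{C|E-E'|}{X}.
\end{equation}
Fix a countable family $\mathcal F$ of such $f$ which, for each $R\in\N$, contains an
$L^1$-dense subset of those supported in $[-R,R]$. Fix also a countable $L^1$-dense
family $\mathcal X$ of such $\chi$.

\begin{lemma}\label{lem:gen}
Suppose that, for all $f\in\mathcal F$ and $\chi\in\mathcal X$,
\begin{equation}\label{gen}
G_X(f,\chi)\longrightarrow\exp\Big(-\int f\Big)\quad\text{as }X\to\infty
\text{ along the powers of two}.
\end{equation}
Then $(E_k)$ has Poisson statistics.
\end{lemma}

\begin{proof}
The definition of $G_X$ makes sense for compactly supported Borel functions
$f:\R\to[0,1]$ and for bounded, compactly supported probability densities $\chi$ on
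$[0,\infty)$. Clearly
$|G_X(f,\chi)-G_X(f,\tilde\chi)|\le\|\chi-\tilde\chi\|_{L^1}$. If $f$ and $\tilde f$ are
supported in a fixed interval and $X$ is large, then \eqref{weyl} and \eqref{prod} give
\[
|G_X(f,\chi)-G_X(\tilde f,\chi)|\le C\|f-\tilde f\|_{L^1},
\]
where $C$ depends only on $\kappa$ and on bounds for $\chi$ and its support. Hence
\eqref{gen} extends to all these $f$ and $\chi$, uniformly for $\chi$ in an
$L^1$-compact set.

Now write an arbitrary $X$ as $xX_0$, where $X_0$ is a power of two and $1\le x<2$. Then
\[
G_X(f,\mathbf 1_{[0,1]})=G_{X_0}\big(f_X,\,x^{-1}\mathbf 1_{[0,x]}\big),\qquad
f_X(y)=f\Big(y\,\frac{\log X}{\log X_0}\Big).
\]
Since $f_X\to f$ in $L^1$, we get $G_X(f,\mathbf 1_{[0,1]})\to\exp(-\int f)$ as
$X\to\infty$. Take $f=\sum_i(1-z_i)\mathbf 1_{U_i}$ with $z_i\in[0,1]$. Then
$G_X(f,\mathbf 1_{[0,1]})$ is the joint generating function of the counts in Definition
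\ref{def:poisson}, and the continuity theorem for generating functions concludes the
proof. \qed
\end{proof}

\begin{remark}\label{rem:stable}
By \eqref{prod} and \eqref{first}, property \eqref{gen} is preserved if each $E_k$ is
moved by $o(1/\log E_k)$. It is also preserved if we add or remove a sequence with
counting function $o(\lambda\log\lambda)$.
\end{remark}

\section{Progressions with separated velocities}
\label{sec:prog}

In this section $f$, $\chi$, $\kappa$, a compact interval $I$ and a number
$\eta\in(0,1/10)$ are fixed, and $X$ is a large power of two. The constants implied by
$\ll$, $\asymp$ and $O$ may depend on the fixed data, but not on $X$ or on $t\in I$.
Constants denoted by $C$ are also independent of $\eta$. We choose $0<b_1<b_2$ with
$\operatorname{supp}\chi\subset[b_1,b_2]$ and put $\cR=[b_1X/2,\,2b_2X]$.

For each $X$, let $\cA$ be a finite set, divided into \emph{blocks}
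$\cA_1,\dots,\cA_K$. To each $a\in\cA$ we attach $C^1$ functions $\mu_a>0$ and $\phi_a$
on $I$, and the progression
\[
E_{a,n}(t)=\mu_a(t)\big(n+\phi_a(t)\big),\qquad n\in\Z .
\]
We introduce the quantities
\[
Y_a(t)=\sum_{n\in\Z}w\big(E_{a,n}(t)-\lambda\big),\qquad
y_a(t)=\frac{\hat w(0)}{\mu_a(t)},\qquad Z_a(t)=Y_a(t)-y_a(t),
\]
of which $Y_a$ and $Z_a$ depend also on $\lambda$. Their sums over $a\in\cA_j$ are
denoted by $Y^j$, $y^j$, $Z^j$. Poisson summation gives
\begin{equation}\label{fourier}
Z_a=\frac1{\mu_a}\sum_{h\ne0}\hat w\Big(\frac h{\mu_a}\Big)\,
e\Big(h\phi_a-\frac{h\lambda}{\mu_a}\Big).
\end{equation}
The interaction between distinct progressions is measured by
\[
\Gamma_{ji}(t,t')=\sum_{a\in\cA_j,\ b\in\cA_i,\ a\ne b}\E\big[Z_a(t)Z_b(t')\big].
\]

\begin{Ass}\label{ass}
Each block $\cA_j$ has a \emph{size} $M_j$ and a \emph{velocity} $v_j$ with the following
properties.
\begin{enumerate}
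\item $X^{3\eta}\le M_j\le X^{1/2-\eta}$, $\#\cA_j\le2M_j$, and
$M_j/2\le\mu_a(t)\le4M_j$ for $a\in\cA_j$ and $t\in I$.
\item $X^{2\eta}\le v_j\le X$ and $v_{j+1}\le v_j/2$. Moreover,
$|E'_{a,n}(t)|\asymp v_j$ whenever $a\in\cA_j$ and $E_{a,n}(t)\in\cR$.
\item Say that $i$ is \emph{close} to $j$ if $i\ge j$ and $v_i>X^{-2\eta}v_j$. In this
case
\[
\int_{I\cap(I-s)}|\Gamma_{ji}(t,t+s)|\,dt\ll X^{-\eta/4}
\qquad\text{for all }|s|\le X^\eta/v_j .
\]
\end{enumerate}
\end{Ass}

We note some consequences. There are at most $1+\log_2X$ blocks, and at most
$1+2\eta\log_2X$ indices are close to a given one. Since $w$ is supported in $[-1,1]$ for
large $X$, at most one term in $Y_a$ is nonzero. Since $X/\mu_a\gg X^{1/2}$, formula
\eqref{fourier} and the rapid decay of $\hat\chi$ show that $\E Z_a$ is negligible. Thus
\begin{equation}\label{basic}
0\le Y_a\le1,\qquad\E Y_a=y_a+O(X^{-10}),\qquad\E Z_a^2\ll\frac1{M_j},\qquad
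y^j\le\frac C{\log X}
\end{equation}
for $a\in\cA_j$.

Let $W_j(t)$ be the product of the factors $1-Y_b(t)$ over all $b$ in the blocks $\cA_i$
with $i>j$ and $i$ not close to $j$. The next lemma is the main step: a block is almost
uncorrelated with this product over the much slower blocks.

\begin{lemma}\label{lem:decor}
Under Assumptions \ref{ass}, uniformly in $j$,
\[
\int_I\big|\E\big[Z^j(t)W_j(t)\big]\big|\,dt\ll X^{-\eta/8}.
\]
\end{lemma}

\begin{proof}
Since $X^\eta/v_j\le X^{-\eta}$, we can divide $I$ into intervals $J$ of a common length
$\tau$, with $X^\eta/(2v_j)\le\tau\le X^\eta/v_j$. Choose a point $t_J$ in each of them.

We first freeze the slow blocks. Let $t\in J$, and let $b\in\cA_i$ occur in $W_j$. There
are $O(X/M_i)$ integers $n$ which contribute to $Y_b(t)$ or to $Y_b(t_J)$ for some
$\lambda\in[b_1X,b_2X]$. For each of them $E_{b,n}$ stays in $\cR$ on $J$, and varies
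there by $O(v_i\tau)=O(X^{-\eta})$. By \eqref{first},
\[
\E|Y_b(t)-Y_b(t_J)|\ll X^{-\eta}/M_i .
\]
We sum over $b$ and use \eqref{prod}. As $0\le W_j\le1$, we obtain
\[
\E|W_j(t)-W_j(t_J)|^2\ll X^{-\eta}\log X .
\]
On the other hand $\E Z^j(t)^2=\Gamma_{jj}(t,t)+O(1)$ by \eqref{basic}, so that
$\int_I\E Z^j(t)^2\,dt\ll1$. By the Cauchy--Schwarz inequality, replacing $W_j(t)$ by
$W_j(t_J)$ on each $J$ changes the integral in the statement by $O(X^{-\eta/3})$.

Next, let $\epsilon(t)$ be the sign of $\E[Z^j(t)W_j(t_J)]$ for $t\in J$. It does not
depend on $\lambda$. Hence
\begin{align*}
\int_J\big|\E[Z^j(t)W_j(t_J)]\big|\,dt
&=\E\Big[W_j(t_J)\int_J\epsilon(t)Z^j(t)\,dt\Big]\\
&\le\Big(\iint_{J\times J}\big|\E[Z^j(t)Z^j(t')]\big|\,dt\,dt'\Big)^{1/2}.
\end{align*}
There are $|I|/\tau$ intervals $J$. By another application of the Cauchy--Schwarz
inequality, it is enough to prove that
\begin{equation}\label{cov}
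\frac1\tau\iint_{t,t'\in I,\ |t-t'|\le\tau}\big|\E[Z^j(t)Z^j(t')]\big|\,dt\,dt'
\ll X^{-\eta/4}.
\end{equation}
We have
\[
\E[Z^j(t)Z^j(t')]=\Gamma_{jj}(t,t')+\sum_{a\in\cA_j}\E[Z_a(t)Z_a(t')],
\]
and the first term satisfies \eqref{cov} by the third of Assumptions \ref{ass}.

It remains to treat the sum over $a$, which is always $O(1)$ by \eqref{basic}. Let $B$ be
a large constant. The pairs with $|t-t'|\le B/v_j$ contribute
$O(1/(v_j\tau))=O(X^{-\eta})$ to \eqref{cov}. Suppose now that $B/v_j<|t-t'|\le\tau$, and
that $|E_{a,n}(t)-\lambda|\le1$ with $\lambda\in[b_1X,b_2X]$. Between $t$ and $t'$ the
point $E_{a,n}$ stays in $\cR$ and moves monotonically, by more than $2$ and by
$O(X^\eta)$. The step of the progression is at least $X^{3\eta}/2$. Therefore no point
$E_{a,n'}(t')$ lies within distance $1$ of $\lambda$. This shows that
$\E[Y_a(t)Y_a(t')]=0$, and so $\E[Z_a(t)Z_a(t')]=O(M_j^{-2})$ by \eqref{basic}. These
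pairs contribute $O(1/M_j)=O(X^{-3\eta})$ to \eqref{cov}, which is thus proved. \qed
\end{proof}

\begin{theorem}\label{thm:prog}
Under Assumptions \ref{ass}, for almost every $t\in I$,
\[
\limsup_{X\to\infty}\Big|\,\E\prod_{a\in\cA}\big(1-Y_a(t)\big)
-\exp\Big(-\sum_{a\in\cA}y_a(t)\Big)\Big|\le C\eta ,
\]
where $X$ runs through the powers of two.
\end{theorem}

\begin{proof}
We omit $t$ from the notation. Let $V_j$ be the product of the factors $1-Y_a$ over
$a\in\cA_j\cup\dots\cup\cA_K$, and let $V_{K+1}=1$. Since $0\le Y_a\le1$,
\[
\prod_{a\in\cA_j}(1-Y_a)=1-Y^j+R_j,\qquad
0\le R_j\le\sum_{a,b\in\cA_j,\ a\ne b}Y_aY_b .
\]
It follows that
\[
V_j-(1-y^j)V_{j+1}=-Z^jW_j+Z^j(W_j-V_{j+1})+R_jV_{j+1}.
\]
Here $|Z^j|\le Y^j+y^j$. By \eqref{prod}, $|W_j-V_{j+1}|$ is at most the sum of the $Y^i$
over the indices $i>j$ close to $j$. Furthermore, by \eqref{basic},
\[
\sum_{a\in\cA_j,\ b\in\cA_i,\ a\ne b}\E[Y_aY_b]\le y^jy^i+|\Gamma_{ji}(t,t)|+O(X^{-1}).
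\]
Taking averages, we find
\[
\big|\E V_j-(1-y^j)\E V_{j+1}\big|\le\big|\E[Z^jW_j]\big|
+\sum_{i\text{ close to }j}\big(2y^jy^i+|\Gamma_{ji}(t,t)|+O(X^{-1})\big).
\]
Since $0\le1-y^j\le1$, these inequalities can be iterated. Using the bounds for $y^j$ and
for the number of close pairs of indices, we get
\[
\Big|\E V_1-\prod_{j=1}^K(1-y^j)\Big|\le C\eta+O\Big(\frac1{\log X}\Big)+\Theta_X(t),
\]
where
\[
\Theta_X(t)=\sum_j\big|\E[Z^jW_j]\big|+\sum_j\ \sum_{i\text{ close to }j}|\Gamma_{ji}(t,t)| .
\]
By Lemma \ref{lem:decor} and Assumptions \ref{ass},
$\int_I\Theta_X(t)\,dt\ll X^{-\eta/8}\log^2X$. This is summable over the powers of two,
so $\Theta_X(t)\to0$ for almost every $t$. Finally,
$\prod_j(1-y^j)=\exp(-\sum_jy^j)+O(1/\log X)$ by \eqref{basic}. \qed
\end{proof}

\section{Poisson statistics for tensor products}
\label{sec:main}

We consider four kinds of spectra, each depending on a real parameter $t$. In the first
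two, $p_m$ and $q_m$ are real sequences with $p_m=m^2+O(1)$ and $q_m=m^2+O(1)$.
\begin{enumerate}
\item[(I)] The numbers $\sqrt{(p_m+t)(p_n+t)}$ with $1\le m<n$. Here $\kappa=1/2$.
\item[(II)] The numbers $\sqrt{(p_m+t)(q_n+t)}$ with $m,n\ge1$, under the hypothesis
$\liminf_m|p_m-q_m|>0$. Here $\kappa=1$.
\end{enumerate}
In the other two, $S$ is a nonempty subset of $\{1,-1\}$, and we are given real sequences
\[
p^\sigma_m=m+\alpha_\sigma+O(1/m),\quad\sigma\in S,\qquad\qquad q_n=n+\beta+O(1/n),\quad q_n>0 .
\]
\begin{enumerate}
\item[(III)] The numbers $(p^\sigma_m+\sigma t)\,q_n$ with $\sigma\in S$ and $m,n\ge1$.
Here $\kappa=\#S$.
\item[(IV)] The same numbers, restricted to $m\ge n$. Here $\kappa=\#S/2$.
\end{enumerate}
The parameter $t$ ranges over an open interval $\mathcal I$ on which all the factors are
positive, and the numbers are listed in increasing order with multiplicity. The number
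with indices $m,n$ is comparable to $mn$ and equals $mn\,(1+O(1/m+1/n))$, locally
uniformly in $t$. Hence \eqref{weyl} holds with the stated value of $\kappa$.

\begin{theorem}\label{main}
In each of the cases {\rm (I)--(IV)}, and for almost every $t\in\mathcal I$, the spectrum
satisfies \eqref{gen}. Consequently it has Poisson statistics, and its gaps obey the
exponential law \eqref{gaps}.
\end{theorem}

For the proof we fix a compact interval $I\subset\mathcal I$ and $f,\chi,\eta$ as in
Section \ref{sec:prog}. For each power of two $M\in[X^{3\eta},X^{1/2-\eta}]$ we form the
following blocks of size $M$. In all of them $m$ runs through the integers of $[M,2M)$.
\begin{enumerate}
\item[(a)] In cases (I) and (II): the progressions with $\mu=\sqrt{p_m+t}$ and $\phi=0$,
and in case (II) also those with $\mu=\sqrt{q_m+t}$ and $\phi=0$. The velocity is $X/M^2$.
\item[(b)] In case (III): the progressions with $\mu=p^\sigma_m+\sigma t$ and
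$\phi=\beta$, for $\sigma\in S$. The velocity is $X/M$.
\item[(c)] In cases (III) and (IV): the progressions with $\mu=q_m$ and
$\phi=\alpha_\sigma+\sigma t$, for $\sigma\in S$. The velocity is $M$.
\end{enumerate}
We number the blocks by decreasing velocity. The first two of Assumptions \ref{ass} are
then immediate. Blocks of type (b) have velocity at least $X^{1/2+\eta}$, and those of
type (c) at most $X^{1/2-\eta}$. Therefore two close blocks are always of the same type.

To check the third assumption, let $M\le M'$ be the sizes of two close blocks. We write
$a,m,h$ for indices belonging to the first and $b,m',h'$ for indices belonging to the
second. By \eqref{fourier}, $\E[Z_aZ_b]$ equals
\begin{equation}\label{expand}
\frac1{\mu_a\mu_b}\sum_{h,h'\ne0}\hat w\Big(\frac h{\mu_a}\Big)\,
\overline{\hat w\Big(\frac{h'}{\mu_b}\Big)}\;e(h\phi_a-h'\phi_b)\;
\hat\chi\Big(X\Big(\frac h{\mu_a}-\frac{h'}{\mu_b}\Big)\Big),
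\end{equation}
where one of the progressions is taken at $t$ and the other at $t+s$. Put
$H=X^{\eta/10}$. The functions $\hat f$ and $\hat\chi$ decay rapidly, and
$\hat w(\theta)=L^{-1}\hat f(\theta/L)$. So, with an error $O(X^{-10})$, we may restrict
\eqref{expand} to
\begin{equation}\label{trunc}
|h|\le HM,\qquad|h'|\le HM',\qquad
\Big|\frac h{\mu_a}-\frac{h'}{\mu_b}\Big|\le\frac HX .
\end{equation}
These conditions force $h$ and $h'$ to have the same sign, and in counting solutions we
may assume both positive. Each term is $O(1/(MM'))$. We shall use the divisor bound in
the form $d(k)\log X\ll H$ for $1\le k\le X^2$.

\begin{lemma}\label{lem:ab}
The third of Assumptions \ref{ass} holds for blocks of type {\rm (a)} and {\rm (b)}.
\end{lemma}

\begin{proof}
Here the block of size $M$ is the faster one. In a block of velocity $v$ we have
$|\mu'|/\mu\asymp v/X$, so $\mu_b(t+s)=\mu_b(t)(1+O(X^{\eta-1}))$. Put
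$r_{ab}(t)=\mu_b(t)/\mu_a(t)$. Then \eqref{trunc} implies
\begin{equation}\label{near}
|h\,r_{ab}(t)-h'|\le\delta,\qquad\text{where }\delta\asymp HM'X^{\eta-1}.
\end{equation}
Since $MM'\le X^{1-2\eta}$, we have
\begin{equation}\label{delta}
\delta M\ll HX^{-\eta}.
\end{equation}
In particular $h'$ is determined by $h$, and it suffices to prove that
\begin{equation}\label{goal}
\frac1{MM'}\sum_{a\ne b}\ \sum_{1\le h\le HM}
\big|\{t\in I:\|h\,r_{ab}(t)\|\le\delta\}\big|\ll X^{-\eta/4}.
\end{equation}
If $|r_{ab}'|\asymp\ell_{ab}$ on $I$, then $r_{ab}$ is monotone, and the measure in
\eqref{goal} is
\begin{equation}\label{meas}
O\Big(\delta+\frac\delta{h\,\ell_{ab}}\Big).
\end{equation}
The first term, summed over all $a,b,h$, contributes $O(\delta MH)$ to \eqref{goal}.

\emph{Type} (b). Let $\sigma,\sigma'$ be the signs belonging to $a,b$. Then
$r_{ab}'=(\sigma'\mu_a-\sigma\mu_b)/\mu_a^2$. We can take $\ell_{ab}=|m-m'|/M^2$ if
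$\sigma=\sigma'$, in which case $m\ne m'$, and $\ell_{ab}=(m+m')/M^2$ otherwise. The
second term of \eqref{meas} thus contributes
\[
\ll\frac\delta{MM'}\sum_{m,m',h}\frac{M^2}{h\,(1+|m-m'|)}\ll\delta M\log^2X .
\]

\emph{Type} (a), $m\ne m'$. Put $k=m'-m$. We have
\[
r'_{ab}=\frac{r_{ab}\,(\mu_a^2-\mu_b^2)}{2\mu_a^2\mu_b^2},\qquad
|\mu_a^2-\mu_b^2|\asymp|k|M',
\]
so we can take $\ell_{ab}=|k|/M^3$. We need only consider the triples $(a,b,h)$ for which
\eqref{near} holds with some $t$ and $h'$. For these $h'\ne h$, because
$|r_{ab}-1|\gg1/M$ while $\delta M\to0$. Moreover $r_{ab}=(m'/m)(1+O(M^{-2}))$, so
multiplication of \eqref{near} by $m$ gives
\[
|hk-(h'-h)m|=|hm'-h'm|\ll HM'/M .
\]
For fixed $h$ and $k$, the nonzero integer $(h'-h)m$ therefore has $O(HM'/M)$ possible
values. By the divisor bound, $m$ has $O(H^2M'/M)$ possible values. The second term of
\eqref{meas} contributes
\[
\ll\frac\delta{MM'}\sum_{1\le h\le HM}\ \sum_{0<|k|\le2M'}
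\frac{M^3}{h|k|}\cdot\frac{H^2M'}M\ll\delta MH^2\log^2X .
\]

\emph{Type} (a), $m=m'$. This occurs only in case (II), with $M=M'$. By the hypothesis on
$p_m-q_m$ we have $|r_{ab}-1|\asymp M^{-2}$. Since $HM\cdot M^{-2}\to0$, it follows that
$\|h\,r_{ab}\|=h|r_{ab}-1|$, and the set in \eqref{goal} is empty unless
$h\ll\delta M^2$. There are $O(M)$ such pairs $(a,b)$, and they contribute $O(\delta M)$.

By \eqref{delta}, all the contributions are $O(H^3X^{-\eta}\log^2X)$. This proves
\eqref{goal}. \qed
\end{proof}

\begin{lemma}\label{lem:c}
The third of Assumptions \ref{ass} holds for blocks of type {\rm (c)}.
\end{lemma}

\begin{proof}
Now the steps $\mu_a=q_m$ and $\mu_b=q_{m'}$ do not depend on $t$, and $M'<X^{2\eta}M$.
Let $\sigma,\sigma'$ be the signs belonging to $a,b$. For fixed $s$, the sum over
$a\ne b$ of the truncated expressions \eqref{expand} is a trigonometric polynomial
\[
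\sum_{|k|\le2HM'}c_k\,e(kt).
\]
Its coefficient $c_k$ is $O(1/(MM'))$ times the number of solutions of \eqref{trunc} with
$a\ne b$ and $\sigma h-\sigma'h'=k$. The last condition in \eqref{trunc} gives
\begin{equation}\label{cross}
|hq_{m'}-h'q_m|\ll HMM'/X=o(1).
\end{equation}
If $k=0$, then $\sigma=\sigma'$ and $h=h'$. Hence $m\ne m'$, which contradicts
\eqref{cross}. So $c_0=0$.

Let $k\ne0$ and fix $\sigma,\sigma'$. Then $h$ determines $h'$, and
$\gcd(h,h')=\gcd(h,k)$. From \eqref{cross} and the expansion of $q_m$ we get
\[
hm'-h'm=\beta(h'-h)+O(HM'/M).
\]
For fixed $h$, the integer on the left thus has $O(HM'/M)$ possible values. Each of them
confines $m$ to one residue class modulo $h/\gcd(h,k)$, and then $m$ determines $m'$. The
number of solutions is therefore
\[
\ll\frac{HM'}M\sum_{1\le h\le HM}\Big(1+\frac{M\gcd(h,k)}h\Big)
\ll\frac{HM'}M\big(HM+M\,d(|k|)\log X\big)\ll H^2M' .
\]
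Hence $c_k\ll H^2/M$. By Parseval's identity and $M\ge X^{3\eta}$,
\[
\int_I\Big|\sum_kc_k\,e(kt)\Big|^2dt\ll\frac{H^5M'}{M^2}\le H^5X^{-\eta}=X^{-\eta/2}.
\]
The Cauchy--Schwarz inequality completes the proof. \qed
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.}
We compare the spectrum with the progressions. Only the points in $[b_1X-2,\,b_2X+2]$
matter. The indices of such an eigenvalue satisfy $mn\asymp X$, and we call the
eigenvalue \emph{regular} if $\min(m,n)$ lies in one of the ranges $[M,2M)$ used above.
For the other eigenvalues we have $\min(m,n)<2X^{3\eta}$ or
$X^{1/2-\eta}<\min(m,n)\le CX^{1/2}$. Each value $l$ of the minimum occurs at most $CX/l$
times, so there are at most $C\eta X\log X+O(X)$ such eigenvalues. By \eqref{prod} and
\eqref{first}, omitting them changes $G_X(f,\chi)$ by at most $C\eta+o(1)$.

In a regular eigenvalue we replace the factor with the larger index by the leading part
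of its expansion. For $m<n$, for instance, we use
\[
\sqrt{(p_m+t)(p_n+t)}=n\sqrt{p_m+t}+O(m/n)
\]
in case (I), and
\[
(p_m^\sigma+\sigma t)\,q_n=(p_m^\sigma+\sigma t)(n+\beta)+O(m/n)
\]
in case (III). For $m>n$ in cases (III) and (IV) we use
\[
(p_m^\sigma+\sigma t)\,q_n=q_n(m+\alpha_\sigma+\sigma t)+O(n/m).
\]
This matches the relevant regular eigenvalues one to one with the points of the
progressions (a)--(c), and moves each of them by $O(X^{-2\eta})$. By \eqref{prod} and
\eqref{first} the resulting error is $O(X^{-2\eta}\log X)$. Each progression has at most
one point at which $w(\,\cdot-\lambda)\ne0$. Hence
\[
\Big|G_X(f,\chi)-\E\prod_{a\in\cA}(1-Y_a)\Big|\le C\eta+o(1).
\]
In each of the four cases $\sum_a1/\mu_a=\kappa(1-8\eta)\log X+O(1)$. Since
$\hat w(0)=L^{-1}\int f$, this gives
\[
\sum_{a\in\cA}y_a=(1-8\eta)\int f+o(1).
\]
By Lemmas \ref{lem:ab} and \ref{lem:c}, Theorem \ref{thm:prog} applies. We conclude that,
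for almost every $t\in I$ and along the powers of two,
\[
\limsup_{X\to\infty}\Big|G_X(f,\chi)-\exp\Big(-\int f\Big)\Big|\le C\eta .
\]
Now let $\eta$ run through a sequence tending to zero, $f$ through $\mathcal F$, $\chi$
through $\mathcal X$, and $I$ through a countable exhaustion of $\mathcal I$. We obtain
\eqref{gen} outside a single null set of values of $t$. The remaining assertions follow
from Lemmas \ref{lem:gen} and \ref{lem:gaps}. \qed

\section{Examples}
\label{sec:ex}

We begin with the operator $A_c$ on $(\R/2\pi\Z)^2$. It commutes with the two reflections
and with the exchange of the variables, so that almost all of its eigenvalues have
multiplicity at least eight. Let $\mathcal H$ be the space of $L^2$ functions which
change sign under each of these three maps. On $\mathcal H$ the operator has the
orthogonal basis of eigenfunctions
\[
\sin mx_1\,\sin nx_2-\sin nx_1\,\sin mx_2,\qquad1\le m<n,
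\]
with eigenvalues $(m^2+c)(n^2+c)$. This is case (I) with $p_m=m^2$ and $t=c$.

\begin{corollary}\label{cor:Ac}
For almost every $c>0$, the spectrum of $A_c^{1/2}$ on $\mathcal H$ has Poisson
statistics and satisfies \eqref{gaps} with $\kappa=1/2$. Moreover, for all $s>0$ and all
integers $j\ge0$,
\[
\lim_{X\to\infty}\frac1X\Big|\Big\{\lambda\in[0,X]:
D_c\Big(\lambda+\frac{2s}{\log X}\Big)-D_c(\lambda)=2j\Big\}\Big|=e^{-s}\frac{s^j}{j!}.
\]
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{main}. The function $D_c$ counts each pair $m<n$
twice. The $O(\sqrt X)$ diagonal pairs affect only a set of $\lambda$ of measure
$O(\sqrt X)$. \qed
\end{proof}

The Dirichlet divisor problem itself, $c=0$, behaves differently. The jumps of $D_0$ are
at the integers, so the limit above equals $1$ for $j=0$. Thus almost every positive
value of $c$, however small, changes the local law completely, although the leading term
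of Weyl's formula stays the same.

Next we give an example in which no symmetry has to be removed. Let
$P_i=-d^2/dx^2+V_i$, $i=1,2$, be Sturm--Liouville operators on $(0,\pi)$ with smooth real
potentials and Dirichlet conditions. The eigenvalues of $P_i$ are
$m^2+\pi^{-1}\int_0^\pi V_i+o(1)$; see \cite{PT}.

\begin{corollary}
Suppose that $\int_0^\pi V_1\ne\int_0^\pi V_2$. For almost every $c$ such that $P_1+c$
and $P_2+c$ are positive, and for every bounded real function $V$ on $(0,\pi)^2$, the
square roots of the positive eigenvalues of
\[
(P_1+c)\otimes(P_2+c)+V(x_1,x_2)
\]
have Poisson statistics and satisfy \eqref{gaps} with $\kappa=1$.
\end{corollary}

\begin{proof}
For $V=0$ this is case (II). By the min-max principle, $V$ moves the $k$-th eigenvalue by
$O(1)$, and hence its square root $E_k$ by $O(1/E_k)$. Remark \ref{rem:stable} applies.
\qed
\end{proof}

Cases (III) and (IV) give operators of second order. The Grushin operator with magnetic
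flux $t\in(0,1)$,
\[
P_t=-\partial_x^2+x^2(-i\partial_y+t)^2\quad\text{on }\R\times\Sp^1 ,
\]
acts on each Fourier mode in $y$ as a harmonic oscillator. Its eigenvalues are
$(2n-1)|k+t|$, with $n\in\N$ and $k\in\Z$. Up to a factor $2$, this is case (III) with
$S=\{1,-1\}$, $p_m^{1}=m-1$, $p_m^{-1}=m$ and $q_n=n-\frac12$. Multiplication of a
sequence by a constant affects only the value of $\kappa$, and we obtain the following.

\begin{corollary}
For almost every $t\in(0,1)$, the eigenvalues of $P_t$ have Poisson statistics and
satisfy \eqref{gaps} with $\kappa=1$.
\end{corollary}

The same conclusion, with the appropriate $\kappa$, holds for the spectra $4n|k+t|$ and
$4n(n+|k+t|)$. They belong to cases (III) and (IV) respectively. U.~Boscain, D.~Prandi and
M.~Seri \cite{BPS} found them for the Laplace--Beltrami operators of the Grushin cylinder
and sphere with an Aharonov--Bohm flux.

The words ``almost every $t$'' cannot be replaced by ``every irrational $t$''. Indeed, let
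$F(X,t)$ be the proportion of $\lambda\in[0,X]$ for which $(\lambda,\lambda+1/\log X]$
contains no eigenvalue of $P_t$. This is a continuous function of $t$. If $t$ is
rational, the spectrum lies in an arithmetic progression, and $F(X,t)\to1$. By Baire's
theorem, $\limsup_XF(X,t)=1$ on a dense $G_\delta$ set of values of $t$, whereas Poisson
statistics would give the limit $e^{-1}$. It remains open whether a Diophantine condition
on $t$ is sufficient, and whether Corollary \ref{cor:Ac} holds for every $c>0$.

\end{document}
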